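# Derivations detect dimension: the isomorphism problem for $\mathcal F(\mathbb R^n)$ and $C^k([0,1]^n)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Lipschitz-free space $\mathcal F(\mathbb R^n)$ does not embed isomorphically into $\mathcal F(\mathbb R^m)$ when $n>m$. More generally, among complete doubling metric spaces, the maximal number of independent Weaver derivations is monotone under linear embeddings of free spaces. The same method gives the isomorphic classification of the spaces $C^k([0,1]^n)$.

## 1. Introduction

For a pointed metric space $M$, let $\mathrm{Lip}_0(M)$ be the space of real Lipschitz functions vanishing at the base point. The Lipschitz-free space $\mathcal F(M)$ is the closed span of the point evaluations in $\mathrm{Lip}_0(M)^*$.

### Previous results

Naor and Schechtman [NS], building on Kislyakov [K], showed that $\mathcal F(\mathbb R^2)$ does not embed into $\mathcal F(\mathbb R)=L^1$. Whether $\mathcal F(\mathbb R^n)$ and $\mathcal F(\mathbb R^m)$ can be isomorphic for $n>m\ge2$ has remained open; see [M, Problem 1]. The survey [Su] calls this problem "perhaps the most important one in Lipschitz-free space theory".

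The closest further results are these.

- For complete $M$, the space $\mathcal F(M)$ contains $L^1$ if and only if $M$ is not purely 1-unrectifiable [AGPP].
- Mason [M] proved that $\mathcal F(\mathbb R^m)$ has the Dunford–Pettis property. This distinguishes it from $\mathcal F(Y)$ for separable Banach spaces $Y$ failing that property.
- Kania and Kąkol [KK] proved that $\mathcal F(\mathbb R^2)$ does not embed into $\mathcal F(\mathbb R\times\mathbb Z)$.

The problem for smooth functions is older. Henkin [H], following Grothendieck, distinguished $C^k$ spaces of one variable from those of several variables; see also [K]. To my knowledge, no two of the spaces $C^k([0,1]^n)$ with $k\ge1$ and $n\ge2$ had been distinguished.

### New results

**Theorem A.** *$\mathcal F(\mathbb R^n)$ is isomorphic to a subspace of $\mathcal F(\mathbb R^m)$ if and only if $n\le m$.*

In particular, $\mathcal F(Y)$ does not embed into $\mathcal F(\mathbb R^m)$ for any infinite-dimensional Banach space $Y$.

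Let $\operatorname{rk}M$ be the maximal number of independent derivations carried by a measure on $M$. The precise definition is in Section 2.

**Theorem B.** *Let $M_0$ be a doubling metric space and $M$ a complete metric space. If $\mathcal F(M_0)$ is isomorphic to a subspace of $\mathcal F(M)$, then $\operatorname{rk}M_0\le\operatorname{rk}M$.*

Section 6 gives consequences for Hausdorff measure and for Carnot groups.

Put $N(k,n)=\binom{n+k-1}{k}$, the number of partial derivatives of order $k$ in $n$ variables.

**Theorem C.** *Let $k,l,m,n\ge1$. If $C^k([0,1]^n)$ is isomorphic to a quotient of $C^l([0,1]^m)$, then $N(k,n)\le N(l,m)$, and in the case of equality $n\le m$. Consequently, the two spaces are isomorphic if and only if $n=m=1$ or $(k,n)=(l,m)$.*

The corresponding problems for $\mathrm{Lip}_0(\mathbb R^n)$ and $\mathcal F(\mathbb Z^n)$ are not settled here.

### Method and credit

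The central idea comes from Schioppa [S]. The Leibniz rule and weak\* continuity reduce questions about Weaver's derivations [W] to pointwise linear algebra. In particular, on a space with $m$ generators, any $m+1$ derivations satisfy a measurable linear relation.

We apply this idea to an arbitrary bounded operator. The operator has a kernel, and the diagonal part of the kernel is a tuple of derivations on the target. A linear relation among these derivations forces the operator to annihilate, asymptotically, plane waves in almost every direction. An embedding cannot do that.

We also use de Leeuw's difference-quotient transform and Sherbert's observation that it gives point derivations over the diagonal. The fact that multiplication commutes with differentiation up to a compact error was exploited in Banach space theory by Bourgain [B]. Testing gradients against plane waves is familiar from compensated compactness.

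Besides standard functional analysis and Calderón–Zygmund theory, we use two published results. Theorems A and B need only the first.

**(E1)** [ANPP, Theorem 2.3]. If $M$ is complete, $W\subset\mathcal F(M)$ is weakly compact and $\varepsilon>0$, then $W\subset\mathcal F(K)+\varepsilon B_{\mathcal F(M)}$ for some compact $K\subset M$ containing the base point.

**(E2)** [DR, Theorem 1.1]. Suppose a vector-valued Radon measure $\Theta$ on $\mathbb R^m$ solves a constant-coefficient system $\sum_{|\beta|\le l}A_\beta\partial^\beta\Theta=0$ of order $l$. Then, almost everywhere for the Lebesgue-singular part of $|\Theta|$,
$$\frac{d\Theta}{d|\Theta|}\in\bigcup_{\eta\in\mathbb R^m\setminus\{0\}}\ker\sum_{|\beta|=l}\eta^\beta A_\beta .$$

### Conventions

Banach spaces are real. Operators, pairings and the dot product are extended complex-linearly when needed. For $u\in\mathcal F(M)+\mathrm i\mathcal F(M)$, we let $\|u\|$ be the supremum of $|\langle u,g\rangle|$ over real 1-Lipschitz $g$. We pair $\mathcal F(M)$ with all Lipschitz functions by letting it annihilate constants. Recall that $\mathcal F(K)\subset\mathcal F(M)$ isometrically when $K\subset M$.

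## 2. Derivations and rank

Let $K$ be a compact metric space, and give $\mathrm{Lip}(K)$ the norm $\max(\|g\|_\infty,\operatorname{Lip}g)$. A sequence is *null* if it is bounded in this norm and tends to $0$ uniformly.

Let $\mu$ be a Borel probability measure on $K$. A *derivation* is a bounded linear map $D:\mathrm{Lip}(K)\to L^\infty(\mu)$ that satisfies $D(gh)=gDh+hDg$ and sends null sequences to weak\*-null sequences.

An *$n$-frame* in $M$ consists of a compact set $K\subset M$, a probability measure $\mu$ on $K$, derivations $D=(D_1,\dots,D_n)$, and functions $\varphi_1,\dots,\varphi_n\in\mathrm{Lip}(K)$ such that
$$D_i\varphi_j=\delta_{ij}\quad\mu\text{-a.e.}$$
We define $\operatorname{rk}M$ as the supremum of those $n$ for which an $n$-frame exists, and as $0$ if there is none. By [S, §2], independent derivations can be normalized to a frame on a set of positive measure. We will use only the definition.

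If countably many measurable $\mathbb R^n$-valued functions span a proper subspace at almost every point, the Gram–Schmidt process gives a measurable unit vector field orthogonal to all of them. The next two lemmas use this fact and adapt arguments from [S, §2].

**Lemma 2.1.** $\operatorname{rk}\mathbb R^m=m$.

*Proof.* The partial derivatives and coordinate functions on $[0,1]^m$, with Lebesgue measure, form an $m$-frame.

Suppose there is an $n$-frame with $n>m$. Choose a measurable unit field $\nu$ orthogonal to $Dy_1,\dots,Dy_m$, where the $y_j$ are the coordinates. The derivation $\nu\cdot D$ annihilates all polynomials. For each $g\in\mathrm{Lip}(K)$ there are polynomials $P_j$ such that $(g-P_j)$ is null: extend $g$, mollify, and approximate in $C^1$ on a ball. Thus $\nu\cdot D=0$. Applying this to the $\varphi_j$ gives $\nu=0$, a contradiction. ∎

**Lemma 2.2.** *Let $\operatorname{rk}M<n$ and let $K\subset M$ be compact. Let $(\Omega,\rho)$ be a finite measure space and $y:\Omega\to K$ a measurable map. Suppose that $\mathcal D:\mathrm{Lip}(K)\to L^\infty(\rho;\mathbb R^n)$ is bounded and linear, sends null sequences to weak\*-null sequences, and satisfies*
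$$\mathcal D(gh)=(g\circ y)\mathcal Dh+(h\circ y)\mathcal Dg.$$
*Then there is a measurable $\nu:\Omega\to S^{n-1}$ such that, for every $g$, we have $\nu\cdot\mathcal Dg=0$ a.e.*

*Proof.* Let $(g_s)$ be uniformly dense in the unit ball of $\mathrm{Lip}(K)$. Suppose that the vectors $\mathcal Dg_s$ span $\mathbb R^n$ on a set of positive measure. Then there are $\varphi_1,\dots,\varphi_n$ among the $g_s$, and a set $E$ of positive measure, such that the matrix $H=(\mathcal D_i\varphi_j)$ has a bounded inverse on $E$.

Normalize $\rho|_E$ to a probability measure, let $\mu$ be the law of $y$, and define
$$(Dg)\circ y=\mathbb E\,[H^{-1}\mathcal Dg\mid y].$$
Conditional expectation is weak\* continuous and commutes with multiplication by functions of $y$. So we obtain an $n$-frame, which is impossible.

Hence there is a measurable unit field $\nu$ orthogonal to every $\mathcal Dg_s$. Weak\* continuity extends the relation to all $g$. ∎

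## 3. Operators into a free space of small rank

**Proposition 3.1.** *Let $M$ be complete with $\operatorname{rk}M<n$. Let $\mu$ be a probability measure on a compact metric space $X$, and let $A_1,\dots,A_n:L^1(\mu)\to\mathcal F(M)$ be bounded operators. Write $A_w=\sum_iw_iA_i$ for $w\in\mathbb R^n$. Then almost every $\theta\in S^{n-1}$ has the following property.*

*If $e_j\in C(X;\mathbb C)$, $|e_j|\le1$, $e_j\to0$ weak\* in $L^\infty(\mu)$, and*
$$\|A_w(\psi e_j)\|\to0\qquad\text{for all }w\perp\theta\text{ and }\psi\in C(X),\tag{3.1}$$
*then $\|A_\theta e_j\|\to0$.*

*Proof.* We may assume that $M$ has at least two points.

**Step 1: a kernel.** For a Lipschitz function $g$ on $M$, put $Sg=(A_1^*g,\dots,A_n^*g)\in L^\infty(\mu;\mathbb R^n)$. Thus
$$\langle A_w\psi,g\rangle=\int\psi\,w\cdot Sg\,d\mu,\qquad |Sg|\le C\operatorname{Lip}g.$$

Let $Z$ be the Stone–Čech compactification of $\{(y,y')\in M^2:y\ne y'\}$. Let $\Phi g\in C(Z)$ be the extension of $(g(y)-g(y'))/d(y,y')$, so that $\|\Phi g\|_\infty=\operatorname{Lip}g$.

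For finitely many $\psi_s\in C(X)$ and Lipschitz $g_s$, we have for a.e. $x$
$$\Big|\sum_s\psi_s(x)Sg_s(x)\Big|\le C\operatorname{Lip}\Big(\sum_s\psi_s(x)g_s\Big)\le C\Big\|\sum_s\psi_s\otimes\Phi g_s\Big\|_{C(X\times Z)}.$$
Indeed, outside a single null set the first inequality holds with any rational constants in place of the $\psi_s(x)$, and hence with any real constants.

The Hahn–Banach and Riesz theorems therefore give a finite $\mathbb R^n$-valued Radon measure $\alpha$ on $X\times Z$ such that
$$\int_X\psi\,Sg\,d\mu=\int_{X\times Z}\psi(x)\Phi g(z)\,d\alpha(x,z).\tag{3.2}$$

**Step 2: the diagonal part of the kernel is a derivation.** Fix a nonempty compact set $K\subset M$. Let $Z_K\subset Z$ be the zero set of the continuous extension of
$$\min\{1,\ d(y,y')+\operatorname{dist}(y,K)\}.$$
If a net of pairs converges to $z\in Z_K$, then by compactness of $K$ both coordinates converge to a point $p(z)\in K$. For bounded continuous $h$ on $M$, the number $h(p(z))$ is the value at $z$ of the extension of $(y,y')\mapsto h(y)$. Hence $p$ is well defined and continuous. For bounded Lipschitz $g,h$,
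$$\Phi(gh)=(g\circ p)\Phi h+(h\circ p)\Phi g\quad\text{on }Z_K.$$

Let $\rho$ be the image of $|\alpha|$, restricted to $X\times Z_K$, under the map $(x,z)\mapsto(x,p(z))$. It is a measure on $X\times K$, whose points we write as $(x,y)$. Let $\mathcal Dg$ be the density with respect to $\rho$ of the corresponding image of $(\Phi g)\,\alpha$. Then:

- $|\mathcal Dg|\le\operatorname{Lip}g$;
- $\mathcal D(gh)=g(y)\mathcal Dh+h(y)\mathcal Dg$ for bounded Lipschitz $g,h$;
- $\mathcal Dg=0$ if $g$ vanishes near $K$.

Call a sequence $(g_j)$ on $M$ *$K$-null* if $\sup_j\operatorname{Lip}g_j<\infty$, $\|g_j\|_\infty\to0$, and $g_j$ vanishes outside the $\delta_j$-neighbourhood of $K$ for some $\delta_j\to0$.

For such a sequence, $\Phi g_j(z)\to0$ at every $z\notin Z_K$. To see this, take a net of pairs converging to $z$. If $d(y,y')$ is eventually bounded below along the net, then $|\Phi g_j(z)|\le C_z\|g_j\|_\infty$. Otherwise $d(y,y')\to0$ and both points eventually stay a fixed distance from $K$, so $\Phi g_j(z)=0$ for large $j$.

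Let $(g_j)$ be $K$-null and let $\chi$ be bounded and Lipschitz. Then $(\chi g_j)$ is $K$-null, and $\mathcal D(\chi g_j)-\chi(y)\mathcal Dg_j=g_j(y)\mathcal D\chi$ tends to $0$ uniformly. Apply (3.2) to $\chi g_j$, and use dominated convergence off $X\times Z_K$. For every bounded sequence $(\psi_j)$ in $C(X;\mathbb C)$, we obtain
$$\int\psi_j(x)\chi(y)\,\mathcal Dg_j\,d\rho=\int\psi_j\,S(\chi g_j)\,d\mu+o(1).\tag{3.3}$$

If $\psi_j=\psi$ is fixed, the right side tends to $0$, because $A_i\psi\in\mathcal F(M)$. The products $\psi(x)\chi(y)$ span a dense subspace of $L^1(\rho)$. Hence $\mathcal Dg_j\to0$ weak\* for every $K$-null sequence.

We also need a truncation.

> **(T)** If $h_j$ are $L$-Lipschitz on $M$ and tend to $0$ uniformly on $K$, there is a $K$-null sequence of $L$-Lipschitz functions $g_j$ with $g_j=h_j$ near $K$.

To prove it, choose $\delta_j\to0$ with $L\delta_j>\max_K|h_j|$, and put
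$$b_j=L(\delta_j-\operatorname{dist}(\cdot,K))_+,\qquad g_j=\max(-b_j,\min(h_j,b_j)).$$

In the situation of (T), $\mathcal Dh_j=\mathcal Dg_j\to0$ weak\*. Taking a constant sequence shows that $\mathcal Dh=0$ whenever $h|_K=0$. By McShane's extension theorem, $\mathcal D$ therefore defines a map on $\mathrm{Lip}(K)$, and this map satisfies the hypotheses of Lemma 2.2.

Let $\nu$ be the unit field given by that lemma. Call $\theta$ *good for $K$* if $\nu\cdot\theta\ne0$ holds $\rho$-a.e. By Fubini's theorem, almost every $\theta$ is good for $K$.

**Step 3: pointwise linear algebra.** Let $\theta$ be good for $K$, let $(e_j)$ satisfy the hypotheses of the proposition, and let $(g_j)$ be $K$-null. We claim that
$$\langle A_\theta e_j,g_j\rangle\to0.\tag{3.4}$$

Let $v\in L^\infty(\rho;\mathbb C^n)$ be a weak\* limit of a subsequence of $e_j(x)\mathcal Dg_j$. Then $\nu\cdot v=0$. For $w\perp\theta$, equations (3.3) and (3.1) give
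$$\int\psi(x)\chi(y)\,w\cdot v\,d\rho=\lim_j\langle A_w(\psi e_j),\chi g_j\rangle=0.$$
By density, $w\cdot v=0$ a.e. So $v=c\theta$ for a scalar function $c$. Since $c\,\nu\cdot\theta=0$ and $\theta$ is good, $v=0$.

Thus $e_j\mathcal Dg_j\to0$ weak\*. Now (3.3), with $\psi_j=e_j$ and $\chi=1$, proves (3.4).

**Step 4: conclusion.** The set
$$W=\Big\{\sum_iA_i\psi_i:\ \psi_i\text{ real},\ |\psi_i|\le1\Big\}$$
is weakly compact, because order intervals in $L^1(\mu)$ are weakly compact. By (E1), there are compact sets $K_s$ with $W\subset\mathcal F(K_s)+s^{-1}B_{\mathcal F(M)}$ for $s=1,2,\dots$. Almost every $\theta$ is good for all the $K_s$. Fix such a $\theta$.

Suppose that the conclusion fails. After passing to a subsequence, there are $c>0$ and 1-Lipschitz functions $h_j\in\mathrm{Lip}_0(M)$ with $|\langle A_\theta e_j,h_j\rangle|>c$. Fix $s>8/c$ and put $K=K_s$. By the Arzelà–Ascoli and McShane theorems, we may assume that $h_j\to h$ uniformly on $K$, where $h$ is 1-Lipschitz on $M$.

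Apply (T) to $h_j-h$, with $L=2$, to obtain $g_j$. The function $h_j-h-g_j$ is 4-Lipschitz and vanishes on $K$. The real and imaginary parts of $A_\theta e_j$ lie in $W$. Therefore
$$c<|\langle A_\theta e_j,h_j\rangle|\le\frac8s+|\langle A_\theta e_j,h\rangle|+|\langle A_\theta e_j,g_j\rangle|.$$
The second term on the right tends to $0$ because $(e_j)$ is weak\*-null. The third tends to $0$ by (3.4). This contradicts the choice of $s$. ∎

### Proof of Theorem A

If $n\le m$, the inclusion $\mathbb R^n\subset\mathbb R^m$ gives an embedding. Suppose that $n>m$ and that $U:\mathcal F(\mathbb R^n)\to\mathcal F(\mathbb R^m)$ is an isomorphic embedding.

Let $X=[0,1]^n$ with Lebesgue measure. Define bounded operators $\Gamma_w:L^1(X)\to\mathcal F(\mathbb R^n)$ by
$$\langle\Gamma_w\psi,f\rangle=\int_X\psi\,\partial_wf\,dx.$$
These functionals belong to $\mathcal F(\mathbb R^n)$, by integration by parts and density. Put $A_w=U\Gamma_w$. By Lemma 2.1 we may choose $\theta$ as in Proposition 3.1. Let $e_j(x)=e^{\mathrm ij\theta\cdot x}$, which is a weak\*-null sequence.

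For $w\perp\theta$ and $\psi\in C_c^\infty((0,1)^n)$, two integrations by parts give
$$\langle\Gamma_w(\psi e_j),f\rangle=-\int e_jf\,\partial_w\psi=\frac1{\mathrm ij}\int e_j\,\partial_\theta(f\,\partial_w\psi)=O(1/j),$$
uniformly for $f$ in the unit ball of $\mathrm{Lip}_0(\mathbb R^n)$. Such $\psi$ are dense in $L^1(X)$, so (3.1) holds.

Hence $\|U\Gamma_\theta e_j\|\to0$, and so $\|\Gamma_\theta e_j\|\to0$. But $\overline{e_j}/j$ is 1-Lipschitz and $\langle\Gamma_\theta e_j,\overline{e_j}/j\rangle=-\mathrm i$. This is a contradiction. ∎

## 4. Plane waves on doubling spaces

Let $(X,\mu,D,\varphi)$ be an $n$-frame with $X$ doubling. Put $D_w=w\cdot D$ and
$$\langle\Gamma_w\psi,f\rangle=\int\psi\,D_wf\,d\mu.$$
This functional of $f$ is weak\* continuous on the unit ball of $\mathrm{Lip}_0(X)$. By the Banach–Dieudonné theorem, $\Gamma_w$ is a bounded operator from $L^1(\mu)$ to $\mathcal F(X)$.

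**Proposition 4.1.** *For every $\theta\in S^{n-1}$ there is a weak\*-null sequence of continuous unimodular functions $e_j$ such that $\inf_j\|\Gamma_\theta e_j\|>0$ and $\|\Gamma_w(\psi e_j)\|\to0$ for all $w\perp\theta$ and $\psi\in C(X)$.*

*Proof.* Put $E_t=\exp(\mathrm it\,\theta\cdot\varphi)$. The exponential series converges in $\mathrm{Lip}(X)$, so
$$D_wE_t=\mathrm it\,(w\cdot\theta)E_t.$$
The functions $E_t/t$ are null as $t\to\infty$. Applying $D_\theta$ shows that $E_t\to0$ weak\*. Also $\langle\Gamma_\theta E_t,E_{-t}/t\rangle=-\mathrm i$, so $\|\Gamma_\theta E_t\|$ is bounded below. It remains to choose suitable $t_j\to\infty$. Below, constants $C$ depend only on the frame.

**A decomposition at scale $r$.** For $0<r<1$, choose a maximal $r$-separated set $\{x_a\}$ and a Borel partition of $X$ into sets $Q_a\subset\overline B(x_a,r)$. Put
$$\eta_a=\min\{1,(2-d(\cdot,x_a)/r)_+\},\qquad \chi_a=\frac{\eta_a}{\sum_b\eta_b},\qquad P_rf=\sum_af(x_a)\chi_a.$$
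Write $b\sim a$ if $d(x_a,x_b)\le4r$. By doubling, each $a$ has at most $C$ such neighbours, and $\operatorname{Lip}\chi_a\le C/r$.

For 1-Lipschitz $f$ we have $\|f-P_rf\|_\infty\le2r$ and $\operatorname{Lip}P_rf\le C$. At distances at least $r$, the second bound follows from the first. At smaller distances it follows from
$$P_rf(x)-P_rf(x')=\sum_a(f(x_a)-f(x))(\chi_a(x)-\chi_a(x')).$$

**The fine part.** For fixed $s\in\mathbb N$, $\psi\in C(X)$ and $w\perp\theta$,
$$\sup_{\operatorname{Lip}f\le1}\Big|\int\psi E_{s/r}D_w(f-P_rf)\,d\mu\Big|\to0\qquad(r\to0).\tag{4.1}$$
Indeed, for any $r_j\to0$ and any 1-Lipschitz $f_j$, the sequence $E_{s/r_j}(f_j-P_{r_j}f_j)$ is null. Its image under $D_w$ is $E_{s/r_j}D_w(f_j-P_{r_j}f_j)$, which is therefore weak\*-null.

**The coarse part.** If $b\not\sim a$, then $\eta_a\chi_b=0$, and the Leibniz rule gives $D\chi_b=0$ a.e. on $Q_a$. Since $\sum_bD\chi_b=0$,
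$$DP_rf=\sum_{b\sim a}(f(x_b)-f(x_a))D\chi_b\quad\text{a.e. on }Q_a.$$
Let $\tau=(a,b,i)$ range over the triples with $b\sim a$ and $1\le i\le n$, and put
$$R(r,t)=\sum_\tau\Big|\int_{Q_a}E_t\,rD_i\chi_b\,d\mu\Big|.$$
Let $\omega_\psi$ be the modulus of continuity of $\psi$. Replacing $\psi$ by $\psi(x_a)$ on $Q_a$ gives, for $|w|\le1$ and $\operatorname{Lip}f\le1$,
$$\Big|\int\psi E_tD_wP_rf\,d\mu\Big|\le4\|\psi\|_\infty R(r,t)+C\omega_\psi(r).\tag{4.2}$$

We claim that for every integer $J\ge2$,
$$\limsup_{r\to0}\sum_{s=1}^JR(r,s/r)\le C\sqrt{J\log J}.\tag{4.3}$$
Choose unimodular numbers $c_{\tau,s}$ such that the sum in (4.3) equals
$$\sum_\tau\int_{Q_a}rD_i\chi_b\sum_sc_{\tau,s}E_{s/r}\,d\mu.$$
By Cauchy–Schwarz and the inequality $1_{Q_a}\le\eta_a$, its square is at most
$$C\sum_\tau\int\eta_a\Big|\sum_sc_{\tau,s}E_{s/r}\Big|^2d\mu\le C\sum_{s,s'}\Big|\int F_{s,s'}E_{(s-s')/r}\,d\mu\Big|,$$
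where $F_{s,s'}=\sum_\tau c_{\tau,s}\overline{c_{\tau,s'}}\,\eta_a$.

Each $F=F_{s,s'}$ satisfies $|F|\le C$ and $\operatorname{Lip}F\le C/r$. If $q=s-s'\ne0$, the functions $h_r=\frac r{\mathrm iq}FE_{q/r}$ are null as $r\to0$, and
$$D_\theta h_r=FE_{q/r}+\frac r{\mathrm iq}E_{q/r}D_\theta F.$$
Integrating gives $\limsup_{r\to0}|\int FE_{q/r}\,d\mu|\le C/|q|$. The terms with $s=s'$ are each at most $C$. Summing over $s,s'$ proves (4.3).

**Choice of the frequencies.** Take a dense sequence of pairs $(\psi,w)$ in $C(X)\times\{w\perp\theta:|w|\le1\}$. For each $J\ge2$, choose $r_J<1/J$ so small that:

- the supremum in (4.1) is below $1/J$ for all $s\le J$ and for the first $J$ pairs;
- some $s_J\in\{1,\dots,J\}$ satisfies $R(r_J,s_J/r_J)\le2C\sqrt{(\log J)/J}$.

Put $e_J=E_{s_J/r_J}$. By (4.1) and (4.2), $\|\Gamma_w(\psi e_J)\|\to0$ for each pair in the dense sequence. By density and linearity, this holds for all $\psi$ and all $w\perp\theta$. ∎

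**Proof of Theorem B.** Suppose that $M_0$ has an $n$-frame with $n>\operatorname{rk}M$, and that $U:\mathcal F(M_0)\to\mathcal F(M)$ is an isomorphic embedding. Choose $\theta$ as in Proposition 3.1 for the operators $A_w=U\Gamma_w$. For the sequence in Proposition 4.1, we get $\|U\Gamma_\theta e_j\|\to0$, while $\|\Gamma_\theta e_j\|$ is bounded below. This is a contradiction. ∎

## 5. Spaces of smooth functions

Let $\mathbb T^n=(\mathbb R/2\pi\mathbb Z)^n$, with normalized Lebesgue measure. Each of $C^k(\mathbb T^n)$ and $C^k([0,1]^n)$ is isomorphic to a quotient of the other. In one direction, use restriction. In the other, choose a smooth compactly supported $\zeta$ whose $2\pi\mathbb Z^n$-translates sum to $1$. Replace the unit cube by one containing $\operatorname{supp}\zeta$ in its interior, and send $f$ to the periodization of $\zeta f$. We may therefore work on tori.

Write $\nabla^kf=(\partial^\beta f)_{|\beta|=k}$ and $\xi^k=(\xi^\beta)_{|\beta|=k}$. In this section, a sequence in $C^l(\mathbb T^m)$ is *null* if it is bounded in $C^l$ and tends to $0$ in $C^{l-1}$. If $(g_j)$ is null and $\chi$ is smooth, then $(\chi g_j)$ is null and
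$$\nabla^l(\chi g_j)-\chi\nabla^lg_j\to0\quad\text{uniformly}.\tag{5.1}$$

In Theorem C, the following lemma is needed only for the equality case.

**Lemma 5.1.** *Let $\Pi$ be a real matrix with $\Pi\eta^l\ne0$ for all $\eta\in\mathbb R^m\setminus\{0\}$. There is a constant $C_0=C_0(\Pi,l,m)$ with the following property.*

*Let $\lambda$ be a finite positive measure on $\mathbb T^m$, with singular part $\lambda^s$, and let $\varepsilon\ge0$. Let $h_j$ be real Borel functions with $|h_j|\le1$, and let $R_j$ be real Borel matrix fields with $|R_j|\le\varepsilon$. Suppose that*
$$\int(h_j\Pi+R_j)\nabla^lg_j\,d\lambda\to0\quad\text{for every null sequence }(g_j).\tag{5.2}$$
*Then:*

*(a) $\displaystyle\limsup_j\int|h_j|\,d\lambda^s\le C_0\varepsilon\|\lambda^s\|$.*

*(b) For every real null sequence $(g_j)$,*
$$\limsup_j\Big|\int h_j\nabla^lg_j\,d\lambda\Big|\le C_0\varepsilon\|\lambda\|\sup_j\|\nabla^lg_j\|_\infty.$$

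*Proof.* By (5.1) and the density of smooth functions in $L^1(\lambda)$, hypothesis (5.2) passes to restrictions of $\lambda$ to Borel sets. Split $\lambda$ into its singular part and the pieces on which its density lies between consecutive powers of $2$. The masses of these pieces are summable. It therefore suffices to prove (a) for singular $\lambda$, where it implies (b), and to prove (b) when $\lambda=\varrho\,dy$ with $A\le\varrho\le2A$ on a set $Y$ and $\varrho=0$ elsewhere.

Fix $\delta>0$. There is $L$ such that, for all $j\ge L$ and all $g\in C^l$,
$$\Big|\int(h_j\Pi+R_j)\nabla^lg\,d\lambda\Big|\le\delta\|\nabla^lg\|_\infty+L\|g\|_{C^{l-1}}.$$
Otherwise, take counterexamples with $L\to\infty$ at increasing indices $j$, normalized by $\|\nabla^lg\|_\infty=1$. They tend to $0$ in $C^{l-1}$. Inserting zeros at the other indices gives a null sequence contradicting (5.2).

By Hahn–Banach, for $j\ge L$ there are matrix measures $\tau_j$ with $\|\tau_j\|\le C\delta$, and vector measures $\kappa_{j,\beta}$ bounded uniformly in $j$, such that
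$$\int h_j\Pi\nabla^lg\,d\lambda=\int d\sigma_j\,\nabla^lg+\sum_{|\beta|<l}\int\partial^\beta g\,d\kappa_{j,\beta},\qquad\sigma_j=\tau_j-R_j\lambda.\tag{5.3}$$
Here and below, $C$ depends only on $\Pi,l,m$.

*Singular case.* Lift the measures periodically to $\mathbb R^m$. Identity (5.3) is a constant-coefficient system for $(h_j\lambda,\sigma_j,(\kappa_{j,\beta})_\beta)$. Up to sign, its principal symbol is
$$(t,Z,z)\mapsto(t\Pi-Z)\eta^l.$$
Since $|\Pi\eta^l|\ge c|\eta|^l$, each vector in its kernel for some $\eta\ne0$ satisfies $|t|\le C|Z|$. As $h_j\lambda$ is singular, (E2) gives
$$\|h_j\lambda\|\le C\|\sigma_j\|\le C(\delta+\varepsilon\|\lambda\|).$$
Letting $\delta\to0$ proves (a).

*Absolutely continuous case.* Put $f_j=h_j\varrho$. Test (5.3) with $g=e^{-\mathrm i\eta\cdot y}$ for $\eta\in\mathbb Z^m\setminus\{0\}$, and take the dot product with $\Pi\eta^l/|\Pi\eta^l|^2$. This gives
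$$f_j=T\sigma_j+u_j,$$
where $T$ is the Fourier multiplier with symbol $Z\mapsto(\Pi\eta^l\cdot Z\eta^l)/|\Pi\eta^l|^2$, set to zero at $\eta=0$. This symbol is real, even, smooth away from $0$ and homogeneous of degree $0$. So $T$ is bounded on $L^2$ and of weak type $(1,1)$.

The real function $u_j$ is the mean of $f_j$ plus smooth homogeneous multipliers of negative degree applied to the $\kappa_{j,\beta}$. Those multipliers have integrable kernels, so $(u_j)$ is relatively compact in $L^1$.

The distribution $T\tau_j=f_j+T(R_j\varrho)-u_j$ is an integrable function, and the weak-type inequality passes to it by mollification. Thus $|T\tau_j|\le\sqrt\delta$ outside a set of measure $C\sqrt\delta$.

Let $\tilde u_j$ be $u_j$ truncated to $[-2A,2A]$. Since $|f_j|\le 2A$, we have $|f_j-\tilde u_j|\le\min(4A,|f_j-u_j|)$. Hence
$$\int_Y|f_j-\tilde u_j|\le|Y|^{1/2}\|T(R_j\varrho)\|_2+C(1+A)\sqrt\delta\le C\varepsilon\|\lambda\|+C(1+A)\sqrt\delta.$$
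For a null sequence, $\nabla^lg_j\to0$ weak\* in $L^\infty(dy)$. Since $(1_Y\tilde u_j)$ is relatively compact in $L^1$, it follows that $\int_Y\tilde u_j\nabla^lg_j\to0$. Letting $\delta\to0$ proves (b). ∎

### Proof of Theorem C

Let $S:C^l(\mathbb T^m)\to C^k(\mathbb T^n)$ be a bounded surjection. Put $N=N(k,n)$ and $N'=N(l,m)$.

**The kernel.** For finite sums,
$$\Big|\sum_s\psi_s(x)\nabla^kSg_s(x)\Big|\le C\Big\|\sum_s\psi_s(x)g_s\Big\|_{C^l}.$$
Apply Hahn–Banach as in Step 1 of Proposition 3.1, with $(\partial^\beta g)_{|\beta|\le l}$ in place of $\Phi g$. We obtain a finite positive measure $\rho$ on $\Omega=\mathbb T^n\times\mathbb T^m$, a bounded real Borel field $a$ of $N\times N'$ matrices, and bounded vector fields $a_\beta$, such that
$$\int\psi\,\nabla^kSg\,dx=\int\psi(x)\Big(a\,\nabla^lg(y)+\sum_{|\beta|<l}a_\beta\,\partial^\beta g(y)\Big)d\rho\tag{5.4}$$
for all $\psi\in C(\mathbb T^n)$ and $g\in C^l(\mathbb T^m)$.

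For each $\theta\in S^{n-1}$, choose distinct nonzero $\xi_j\in\mathbb Z^n$ with $\xi_j/|\xi_j|\to\theta$, and put $e_j(x)=e^{-\mathrm i\xi_j\cdot x}$. A *$\theta$-limit* is a weak\* limit in $L^\infty(\rho;\mathbb C^{N'})$ of a subsequence of $e_j(x)\nabla^lg_j(y)$, where $(g_j)$ is a complex null sequence.

**(I)** *Every $\theta$-limit $v$ satisfies $av\in\mathbb C\theta^k$ a.e.*

Let $q\in\mathbb Z^n$ and let $\chi$ be smooth. By (5.1) and (5.4), along the relevant subsequence,
$$\int e^{-\mathrm iq\cdot x}\chi(y)\,av\,d\rho=\lim_j\int e^{-\mathrm i(\xi_j+q)\cdot x}\,\nabla^kS(\chi g_j)\,dx.$$
The $j$-th integral on the right is a scalar multiple of $(\xi_j+q)^k$. So the limit lies in $\mathbb C\theta^k$. The test functions span a dense subspace of $L^1(\rho)$, which proves (I).

**(II)** *There is a $\theta$-limit $v_\theta$ with $\int av_\theta\,d\rho=\theta^k$.*

By the open mapping theorem, there is a bounded sequence $(G_j)$ in $C^l$ with $SG_j=(\mathrm i|\xi_j|)^{-k}e^{\mathrm i\xi_j\cdot x}$. Choose a subsequence $(G_{j_s})$ converging in $C^{l-1}$. Put $g_{j_s}=G_{j_s}-G_{j_{s+1}}$, and $g_j=0$ at all other indices. This sequence is null, and
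$$\int e_{j_s}\nabla^kSg_{j_s}\,dx=(\xi_{j_s}/|\xi_{j_s}|)^k\to\theta^k.$$
Passing to a further subsequence and using (5.4) proves (II).

**The inequality $N\le N'$.** Let $\Omega_0$ be the set where $a$ is surjective. For $\omega\notin\Omega_0$, the directions $\theta$ with $\theta^k\in\operatorname{range}a(\omega)$ lie in the zero set of a nonzero homogeneous polynomial. They form a null subset of the sphere.

By Fubini's theorem and (I), for almost every $\theta$ we have $av_\theta=0$ a.e. outside $\Omega_0$. Then (II) shows that, for almost every $\theta$,
$$\rho(\Omega_0\cap\{v_\theta\ne0\})>0.\tag{5.5}$$
In particular $\Omega_0\ne\emptyset$, so $N\le N'$.

**The equality case.** Suppose that $N=N'$ and $n>m$. Then $a$ is invertible on $\Omega_0$.

Fix $\omega\in\Omega_0$. The image of the smooth map $\eta\mapsto[a(\omega)\eta^l]$, from $S^{m-1}$ to projective space, has Hausdorff dimension at most $m-1$. The map $\theta\mapsto[\theta^k]$ is an immersion of $S^{n-1}$: where $\theta_1\neq0$, for example, its affine coordinates include all the ratios $\theta_i/\theta_1$. Hence, for almost every $\theta$, the line $a(\omega)^{-1}\mathbb R\theta^k$ contains no $\eta^l$ with $\eta\ne0$.

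By Fubini's theorem, we can fix $\theta$ for which this holds at almost every $\omega\in\Omega_0$ and for which (5.5) holds. Let $P(\omega)$ be the orthogonal projection onto the orthogonal complement of that line. Then $P(\omega)$ satisfies the hypothesis on $\Pi$ in Lemma 5.1 for a.e. $\omega\in\Omega_0$. By (I), $Pv=0$ a.e. on $\Omega_0$ for every $\theta$-limit $v$.

Almost every value of $(P,v_\theta)|_{\Omega_0}$ belongs to its essential range. By (5.5), we can choose such a value $(\Pi,v_0)$ with $v_0\ne0$ and with $\Pi\eta^l\ne0$ for all $\eta\ne0$. For each $\varepsilon>0$, the set
$$E=\{\omega\in\Omega_0:\ |P(\omega)-\Pi|\le\varepsilon,\ |v_\theta(\omega)-v_0|\le\varepsilon\}$$
has positive measure. Normalize $\rho|_E$, let $\lambda$ be the law of $y$, and define
$$h_j(y)=\mathbb E[e_j\mid y],\qquad R_j(y)=\mathbb E[e_j(P-\Pi)\mid y].$$
For every null sequence $(g_j)$,
$$\int(h_j\Pi+R_j)\nabla^lg_j\,d\lambda=\frac1{\rho(E)}\int_Ee_jP\,\nabla^lg_j\,d\rho\to0.$$
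So Lemma 5.1 applies to the real and imaginary parts of $(h_j,R_j)$. Use part (b) with the real and imaginary parts of the sequence $(g_j)$ that defines $v_\theta$. This gives
$$|v_0|-\varepsilon\le\Big|\frac1{\rho(E)}\int_Ev_\theta\,d\rho\Big|\le\limsup_j\Big|\int h_j\nabla^lg_j\,d\lambda\Big|\le4C_0\varepsilon\sup_j\|\nabla^lg_j\|_\infty.$$
Neither $C_0$ nor $(g_j)$ depends on $\varepsilon$. Letting $\varepsilon\to0$ gives $v_0=0$, a contradiction. Hence $n\le m$.

**Classification.** If the two spaces are isomorphic, we apply these conclusions in both directions. This gives $N(k,n)=N(l,m)$ and then $n=m$. For $n\ge2$, the number $N(k,n)$ is strictly increasing in $k$, so $k=l$. For $n=1$, the space $C^k([0,1])$ is isomorphic to $\mathbb R^k\oplus C([0,1])$, and hence to $C([0,1])$, for every $k$. ∎

## 6. Two geometric consequences

**Corollary 6.1.** *If $M$ is complete and $\mathcal F(\mathbb R^n)$ embeds isomorphically into $\mathcal F(M)$, then some compact subset of $M$ has a Lipschitz image of positive measure in $\mathbb R^n$. In particular, $\mathcal H^n(M)>0$.*

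*Proof.* By Theorem B, $M$ has an $n$-frame $(K,\mu,D,\varphi)$. That $\varphi_\#\mu$ is then absolutely continuous is a known type of consequence of [DR]; here is a short derivation.

Polynomial approximation gives $D(g\circ\varphi)=(\nabla g)\circ\varphi$ for $g\in C^1$. Let $\lambda$ be the projection of $\varphi_\#\mu$ to $\mathbb T^n$. Weak\* continuity of $D$ gives $\int\nabla g_j\,d\lambda\to0$ for every null sequence in $C^1(\mathbb T^n)$. Lemma 5.1(a), with $l=1$, $\Pi=I$, $h_j=1$ and $\varepsilon=0$, gives $\lambda^s=0$. Thus $\varphi(K)$ has positive measure. ∎

**Corollary 6.2.** *Let $G$ and $H$ be Carnot groups with Carnot–Carathéodory metrics. If $\mathcal F(G)$ embeds isomorphically into $\mathcal F(H)$, then the horizontal layer of $G$ has dimension at most that of $H$.*

*Proof.* Carnot groups are complete and doubling. By Theorem B, it suffices to show that the rank of such a group equals the dimension $m$ of its horizontal layer. The horizontal fields $X_1,\dots,X_m$ and the first-layer coordinates $\pi_1,\dots,\pi_m$, with normalized Haar measure on a ball, form an $m$-frame.

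For the upper bound, as in Lemma 2.1, it suffices to show that a derivation $D$ annihilating all the $\pi_j$ is zero. Let $f$ be smooth. On $B(y_0,r)$, the function
$$f-f(y_0)-\sum_jX_jf(y_0)\,(\pi_j-\pi_j(y_0))$$
has supremum and Lipschitz constant $o(1)$ as $r\to0$, uniformly for $y_0$ in a compact set. Extend it from the ball with the same bounds. By the Leibniz rule, functions that agree on an open set have the same image under $D$ a.e. on that set. Hence $|Df|\le o(1)$ a.e. on each such ball, and so $Df=0$. Group convolution and weak\* continuity extend this to all Lipschitz $f$. ∎
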